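\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Outer Billiards on Polygons: Universality and Persistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\startproof{\medskip\noindent{\bf Proof: }}
\def\finishproof{$\spadesuit$\medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\maketitle

\begin{abstract}
We prove that every polygon exchange map occurs, up to scale, as a first
return map of outer billiards on some convex polygon. The polygon can be
taken arbitrarily close to any given convex shape, with vertices in the
field of definition of the map. For rectangle exchange maps in general
position the phenomenon is persistent: a small deformation of the map
occurs for almost every polygon having a certain finite pattern of short
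sides. It follows that, with probability tending to $1$ as $n\to\infty$,
the periodic points for a random convex $n$-gon are not dense. The proofs
use no computer calculations.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $P$ be a convex polygon. Given $x$ outside $P$, let $v$ be the vertex
such that $P$ lies to the right of the ray from $x$ through $v$. The
{\it outer billiards map\/} is $T(x)=2v-x$. It is defined off finitely many
rays. The system goes back to Neumann [{\bf N}], and Moser [{\bf M}]
proposed it as a model for the stability problem of celestial mechanics.
See [{\bf S5}] for a survey.

Each periodic point of $T$ lies in an open polygon of periodic points,
called a {\it periodic tile\/}. The following results are the ones closest
to ours.
\begin{itemize}
\item All orbits are bounded when $P$ is quasirational
[{\bf VS}], [{\bf Ko}], [{\bf GS}].
\item Culter proved that every polygon has periodic tiles [{\bf T2}].
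\item Tabachnikov [{\bf T1}] found non-periodic points for the regular
pentagon. They form a self-similar set of measure zero. Belyi, Kanel-Belov,
Rukhovich and Timorin [{\bf BKRT}] found non-periodic points for all regular
$n$-gons with $n\neq 3,4,6$.
\item For a generic trapezoid the periodic tiles are not dense. See Genin
[{\bf G}] and the remark in [{\bf S4}, \S 4.1]. This example relies on the
pair of parallel sides.
\item Schwartz [{\bf S1}], [{\bf S2}] proved that irrational kites have
unbounded orbits.
\item In [{\bf S4}], Schwartz compactified outer billiards on the Penrose
kite and renormalized the resulting polyhedron exchange map. He deduced
that the periodic tiles fill the plane up to a set of Hausdorff dimension
$1$, and suggested that schemes of this kind exist much more generally.
\end{itemize}

These examples raise two questions. Which dynamical systems can occur
inside polygonal outer billiards? And is the picture seen for the regular
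pentagon and the Penrose kite, with dense periodic tiles, the typical one?
We answer the first question for bounded polygonal regions, and we answer
the second in the negative for polygons with many sides.

\subsection{Universality}

A {\it polygon exchange map\/} is a map $S:D\to D$, where $D\subset\R^2$ is
partitioned into finitely many polygons, $S$ is a translation on the
interior of each one, and the images again partition $D$. It is
{\it defined over\/} a field $\F\subset\R$ if all the vertices and
translation vectors lie in $\F^2$.

A partially defined map of the plane {\it has a copy\/} of $S$ if there is
an invertible affine map $H$ with the following property. For every
$x\in D$ outside a finite union of line segments, the orbit of $H(x)$
returns to $H(D)$, and its first return is $H(S(x))$.

\begin{theorem}[Universality]
\label{univ}
Let $S$ be a polygon exchange map, let $K$ be a convex body, and let
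$\epsilon>0$. There is a convex polygon $P$ without parallel sides, within
$\epsilon$ of $K$ in the Hausdorff metric, such that outer billiards on $P$
has a copy of $S$. The map $H$ is a homothety. If $S$ is defined over $\F$,
then $P$ and $H$ can be defined over $\F$.
\end{theorem}

\noindent
{\bf Remarks:}\newline
(i) Everything known to happen for polygon exchange maps therefore happens
in outer billiards, near any shape. For instance, the square $I\times I$ of
a weakly mixing interval exchange [{\bf AF}] gives a polygonal region with
a weakly mixing return map. All of Hooper's maps [{\bf H}] occur as
well.\newline
(ii) Take $\F=\Q(\sqrt5)$, the field of the Penrose kite. A renormalization
theory for outer billiards on all polygons over this field would have to
cover all polygon exchange maps over this field.

\subsection{Persistence}

The polygons in Theorem \ref{univ} satisfy many linear equations. For a
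large class of maps, these equations can be removed.

Let $t=(t_1,\dots,t_d)$ be pairwise non-parallel vectors whose first
coordinates are linearly independent over $\Q$, and likewise whose second
coordinates. Let $\Lambda=\Z t_1+\dots+\Z t_d$. Consider an exchange $S_t$
of rectangles whose translation vectors lie in $\Lambda$, and whose sides
lie on horizontal and vertical lines through points of $\Lambda$. We say
that $S_t$ is {\it in general position\/}. The combinatorics of $S_t$
depends only on the order of the first, and of the second, coordinates of
finitely many points of $\Lambda$. These orders are strict. So substituting
any nearby $t'$ for $t$ gives another rectangle exchange $S_{t'}$.

A {\it pattern\/} is a list $(f_0,\dots,f_N;\epsilon)$ of vectors and a
positive number. The polygon $P$ {\it shows the pattern\/} if, after
rescaling, $P$ contains a unit disk in its interior and, for some
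$\rho\in(0,\epsilon)$, has sides whose vectors are within $\epsilon\rho$ of
$\pm\rho f_0,\dots,\pm\rho f_N$. This is an open condition. It says nothing
about the remaining sides.

Throughout, {\it almost every\/} polygon means every polygon outside a
countable union of algebraic hypersurfaces in the space of $n$-gons.

\begin{theorem}[Persistence]
\label{persist}
Let $S_t$ be a rectangle exchange in general position, and let $U$ be a
neighborhood of $t$. There is a pattern such that, for almost every convex
polygon $P$ showing it, outer billiards on $P$ has copies of some $S_{t'}$
with $t'\in U$. These copies occur arbitrarily far from $P$. The list $t'$
is the image of $d$ sides of $P$ under an invertible linear map.
\end{theorem}

\subsection{The Distribution of Periodic Orbits}

An {\it aperiodic island\/} is an open polygonal region, free of periodic
points, on which the first return map of $T$ is a copy of a minimal
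translation of a $2$-torus.

We define a {\it random convex $n$-gon\/} as follows. Take $n$ independent
standard Gaussian vectors in $\R^2$, subtract their mean from each, sort
them by angle, and lay them end to end.

\begin{theorem}
\label{islands}
Aperiodic islands are common in two senses.
\begin{enumerate}
\item Given a convex body $K$ and $\epsilon>0$, for every sufficiently
large $n$ there is a nonempty open set of convex $n$-gons within $\epsilon$
of $K$, almost all of which have infinitely many aperiodic islands.
\item The probability that a random convex $n$-gon has infinitely many
aperiodic islands tends to $1$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

In particular, it is false that the periodic points are dense, or of full
measure, for almost every convex polygon.

\subsection{Discussion}

Far from $P$, a short side acts on nearby orbits by cutting the plane along
a line and sliding one half along the cut. The positions of these lines can
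be chosen freely by choosing the distance from $P$. We use the slides as
instructions in a program. There are three difficulties: convexity dictates
the order of the slides, it dictates the sense in which they slide, and each
side supplies only one of them. We overcome the first and third with long
periodic orbits that serve as clocks. We overcome the second by carrying
pieces all the way around one another.

The description of the dynamics far from $P$ is standard; see [{\bf VS}],
[{\bf Ko}], [{\bf GS}], [{\bf S3}]. Our guides in \S\ref{guides} extend
Culter's construction. The cancellations behind Theorem \ref{persist} are of
the kind that appear in the stability criterion for periodic orbits
[{\bf T2}, Remark 3]. The device of recording information and then erasing
it reversibly is Bennett's [{\bf B}]. Universality theorems of a different
nature are known for smooth maps [{\bf GTS}] and for ordinary billiards
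[{\bf MR}].

Our results have two limits. First, the orbits we construct are bounded.
We do not decide whether a typical polygon has unbounded orbits.
(For generic centrally symmetric strictly convex $C^1$ tables, see
[{\bf So}].) Second, our polygons have many sides, and we do not show, for
any fixed $n$, that almost every $n$-gon has an aperiodic island.

\subsection{Overview of the Paper}

In \S 2 we define programs and state three structural results: the
Simulation Theorem, the Ordering Theorem and the Table Theorem.
In \S 3 we deduce the theorems above.
In \S 4 we prove the Table Theorem.
In \S 5 we show how to move finite sets of points using slides.
In \S 6 we prove the Ordering Theorem, and in \S 7 the Simulation Theorem.

\section{Structural Results}

\subsection{Slides and Programs}
\label{programs}

The {\it slide\/} with base point $p$ and vector $e\neq0$ is the map
\begin{equation}
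s(x)=\begin{cases}x+e&\text{if }\det(e,x-p)<0,\\
x&\text{if }\det(e,x-p)>0.\end{cases}
\end{equation}
It moves the right side of the directed line $p+\R e$ and fixes the left
side. It is undefined on the line. A {\it word\/} is a finite composition
of slides. A {\it program\/} is a map
\begin{equation}
\Gamma(x)=a-w(x),
\end{equation}
where $a\in\R^2$ and $w$ is a word in which any two parallel vectors agree
up to sign. These vectors, taken up to sign, are the {\it letters\/} of
$\Gamma$. We distinguish two special kinds of program.
\begin{itemize}
\item $\Gamma$ is {\it simple\/} if each letter occurs once.
\item $\Gamma$ is {\it increasing\/} if, for suitable signs, the vectors of
the successive slides have strictly increasing angles, all within an
interval of length less than $\pi$.
\end{itemize}

Conjugating a slide by a translation, or by the negation $x\mapsto-x$, gives
a slide with the same letter. Replacing $e$ by $-e$ only composes the slide
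with a translation. Hence any composition of slides, translations and an odd
number of negations can be {\it rewritten\/} as $a-w(x)$, with the same
letters in the same order. Each line gets moved by an isometry. Neither
these isometries nor $a$ depend on the positions of the lines.

A {\it perturbation\/} of a program is obtained by moving $a$, the letters,
and the base points slightly. A letter must be moved in the same way
wherever it occurs. The base points move independently.

\subsection{Containment}
\label{contain}

Let $B$ be a closed disk, $\Gamma$ a program, and $\Gamma'$ either a program
or an outer billiards map. We say that $\Gamma'$ {\it contains $\Gamma$ over
$B$\/} if there is a homothety $H$ with the following property. Whenever
$x\in B$ and $\Gamma(x)$ is defined, there is some $m\geq1$ with
\begin{equation}
(\Gamma')^m(H(x))=H(\Gamma(x)),\qquad
(\Gamma')^i(H(x))\notin H(B)\quad(0<i<m).
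\end{equation}
This relation is transitive, provided the second disk is chosen to contain
all the orbit segments used in the first containment. Likewise, if $\Gamma$
has a copy of $S$ whose orbits stay in $B$, then $\Gamma'$ has a copy of $S$.

A program $\Gamma'$ contains $\Gamma$ {\it robustly\/} if the following also
holds. The number $m$ is constant, and every small perturbation of $\Gamma'$
contains, with the same $B,H,m$, a perturbation of $\Gamma$ which depends
continuously on it. Moreover each letter of the latter is a specified letter
of the former, divided by the ratio of $H$.

Robustness will always hold for the same reason. We follow $H(B)$ through a
fixed odd number of iterates of $\Gamma'$. Each slide we meet either supplies
a slide of $\Gamma$, or has its line at positive distance from the set being
followed and so acts as a translation. This description survives
perturbation, and rewriting gives the required perturbation of $\Gamma$.

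\subsection{The Three Theorems}

\begin{theorem}[Simulation]
Let $S$ be a polygon exchange map.
\begin{enumerate}
\item Some program $\Gamma$ has a copy of $S$, with $H$ a homothety and with
constant return time.
\item If $S=S_t$ is in general position, we can choose $\Gamma$ so that every
small perturbation has a copy of some $S_{t'}$, with the same return time.
Both $t'$ and $H$ depend continuously on the perturbation, and $t'$ is the
image of $d$ specified letters under an invertible linear map.
\end{enumerate}
\end{theorem}

\begin{theorem}[Ordering]
Over any given disk, every program is robustly contained in an increasing
program.
\end{theorem}

\begin{theorem}[Table]
Let $\Gamma$ be an increasing program with letters $2f_1,\dots,2f_N$, and
let $B$ be a disk.
\begin{enumerate}
\item Arbitrarily near any convex body there is a convex polygon without
parallel sides whose outer billiards map contains $\Gamma$ over $B$.
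\item There is a vector $f_0$ with the following property. Given $\delta>0$
there is $\epsilon>0$ such that, for almost every $P$ showing the pattern
$(f_0,\dots,f_N;\epsilon)$, the map $T$ contains over $B$ perturbations of
$\Gamma$ of size less than $\delta$. These occur arbitrarily far from $P$.
Their letters are the corresponding sides of $P$ times a common factor.
\end{enumerate}
\end{theorem}

\noindent
{\bf Fields:} In the Ordering Theorem, and in Statement 1 of the other two,
if the given map is defined over $\F$ then so are the new map and the
homothety. In \S\S 5--7 this is because all auxiliary points, vectors and
scale factors can be chosen rational, or with coordinates in $\F$ when they
must lie on a given line. For the Table Theorem we prove it in
\S\ref{exact}.

\section{Applications}

\subsection{Proof of Theorem \ref{univ}}

The Simulation Theorem gives a program with a copy of $S$. Choose a disk
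containing the orbits in this copy. Over this disk the program is contained
in an increasing program, by the Ordering Theorem. By Statement 1 of the
Table Theorem, the increasing program is contained, over a sufficiently
large disk, in outer billiards on a polygon near $K$. Now apply
transitivity.

\subsection{Proof of Theorem \ref{persist}}

Combine Statement 2 of the Simulation Theorem with the Ordering Theorem. We
get an increasing program $\Gamma$, a disk $B$ and some $\delta>0$ with the
following property. Every perturbation of $\Gamma$ of size less than
$\delta$ has a copy of some $S_{t'}$, with $t'\in U$ and with orbits in $B$.
The list $t'$ is a linear image of $d$ of its letters. Statement 2 of the
Table Theorem finishes the proof.

\subsection{Proof of Theorem \ref{islands}}

Take $t=(a,b,c)$, with $b=(b_1,b_2)$ and $c=(-c_1,c_2)$. We assume that
$b_i,c_i>0$ and that the six coordinates are algebraically independent. The
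set
\begin{equation}
D=\big([0,b_1]\times[0,c_2]\big)\cup\big([b_1,b_1+c_1]\times[0,b_2]\big)
\end{equation}
is a fundamental domain for $\Z b+\Z c$. Indeed, translation by $-c$ and $-b$
carries the tops of the two rectangles onto a partition of the base, so $D$
covers the torus, and $D$ has area $\det(b,c)$.

Translation by $a$ on the torus defines a rectangle exchange $S_t$ on $D$,
in general position. The map $S_{t'}$ is translation by $a'$ modulo
$\Z b'+\Z c'$. It is minimal when $\det(a',b')$, $\det(b',c')$ and
$\det(c',a')$ are linearly independent over $\Q$. In Theorem \ref{persist}
the vectors $a',b',c'$ are linear images of three sides of $P$, so this holds
for almost every $P$.

The interior of a copy of $D$ then contains no periodic point. Such a point
would have a neighborhood of periodic points, whereas almost every point of
the copy has an infinite orbit. So there is one pattern such that almost
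every polygon showing it has infinitely many aperiodic islands.

For Statement 1, take a polygon close to $K$ with no side parallel to any
$f_i$. Cut its corners so as to insert the sides $\pm\rho f_i$, with $\rho$
tiny, and as many other tiny sides as we like. All nearby polygons show the
pattern.

For Statement 2, let $e_1,\dots,e_n$ be the sides of the random polygon. Its
width perpendicular to a unit vector $u$ is $\frac12\sum|\det(u,e_i)|$. By
the law of large numbers this quantity, divided by $n$, converges in
probability to a positive constant, uniformly in $u$. So, with probability
tending to $1$, the polygon contains a disk of radius $\gamma n$, where
$\gamma>0$ is a constant. The mean of the Gaussian vectors tends to $0$ in
probability. Hence, with probability tending to $1$, each $f_i$ is within
$\epsilon$ of some side. Rescaling by $\rho=1/(\gamma n)$, we see that the
polygon shows the pattern. Finally, the law of the polygon is absolutely
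continuous on the space of $n$-gons modulo translation, so the exceptional
hypersurfaces have probability zero.

\section{Proof of the Table Theorem}

\subsection{The Pinwheel Strips}

Let $P$ be a convex $n$-gon without parallel sides. Put
$u(\phi)=(\cos\phi,\sin\phi)$, and let $v(\phi)$ be the vertex which minimizes
$\det(u(\phi),\cdot)$. Let
$\dots<\phi_0<\phi_1<\dots$ be the angles parallel to sides, so that
$\phi_{j+n}=\phi_j+\pi$. Let $e_j$ be the vector of the corresponding side,
signed so as to point along $u(\phi_j)$.

At $\phi=\phi_j$, exactly one of $v(\phi)$ and $v(\phi+\pi)$ jumps. Call the
other one $o_j$. It is the vertex farthest from side $j$. We may give any
chosen side the index $0$, and we arrange that it is $v(\phi)$ which jumps at
$\phi_0$.

For $\phi\in(\phi_j,\phi_{j+1})$ put $V_j=2(v(\phi+\pi)-v(\phi))$. Then
\begin{equation}
\label{jump}
V_{j-1}=V_j+2e_j,\qquad o_{j+1}-o_j=\zeta_jV_j,\qquad
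\zeta_j\in\{0,\pm\tfrac12\}.
\end{equation}
The number $W_j=\det(u(\phi_j),V_j)$ is twice the width of $P$ perpendicular
to side $j$. Define
\begin{equation}
N_j=\frac{u(\phi_j)}{W_j},\qquad \ell_j(x)=\det(N_j,x),\qquad
\Sigma_j=\{x:|\ell_j(x-o_j)|<\tfrac12\}.
\end{equation}
We have $\ell_j(V_{j-1})=\ell_j(V_j)=1$. Hence $N_{j+1}-N_j=\alpha_jV_j$,
where
\begin{equation}
\label{alpha}
\alpha_j=\det(N_j,N_{j+1})
=\int_{\phi_j}^{\phi_{j+1}}\frac{d\phi}{\det(u(\phi),V_j)^2}.
\end{equation}
We call $\alpha_0,\dots,\alpha_{n-1}$ the {\it frequencies\/} of $P$. The
{\it far end\/} of $\Sigma_j$ is the part lying sufficiently far out in the
direction $u(\phi_j)$. The required distance is locally uniform in $P$. Put
$\psi=T^2$.

\begin{lemma}[Pinwheel]
A point in the far end of $\Sigma_j$ moves under $\psi$ by steps $V_j$ until
it reaches the closure of $\Sigma_{j+1}$, far out in the direction
$u(\phi_{j+1})$. On the far end of $\Sigma_n$ we have $T(x)=2o_0-x$.
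\end{lemma}

\startproof
This is well known; compare [{\bf S3}, \S 2.2]. The map $T$ reflects the ray
$v(\phi)+\R_+u(\phi)$ in the point $v(\phi)$. So $\psi(x)=x+V_j$ for distant
points whose angle lies well inside $(\phi_j,\phi_{j+1})$.

Near the angle $\phi_j$, the step changes from $V_{j-1}$ to $V_j$ across the
line $\ell_j(x-o_j)=-\frac12$. Indeed, if $v(\phi)$ jumps at $\phi_j$, this
line extends side $j$. If $v(\phi+\pi)$ jumps, then $T$ is the reflection in
$o_j$ here, and it carries this line to the one extending side $j$.

Since $\ell_{j+1}(V_j)=1$, the orbit cannot jump over $\Sigma_{j+1}$. The last
statement holds because $v(\phi)=o_0$ for $\phi$ near $\phi_n$.
\finishproof

Suppose that $x$ lies in the far end of $\Sigma_0$, and that its $\psi$-orbit
first enters the far end of $\Sigma_n$ at $y$. Then $2o_0-y$ is the first
return of the $T$-orbit of $x$ to the far end of $\Sigma_0$. The earlier even
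iterates have left this end. An earlier odd iterate in it would come from an
earlier even iterate in the far end of $\Sigma_n$.

\subsection{Guides}
\label{guides}

A {\it guide\/} is a sequence $z_0,\dots,z_n$ with
\begin{equation}
z_{j+1}=z_j+\kappa_jV_j,\qquad z_n=2o_0-z_0.
\end{equation}
It is determined by the real numbers $\kappa_j$, because
$z_0=o_0-\frac12\sum\kappa_jV_j$. Its {\it offsets\/} are
$\tau_j=\ell_j(z_j-o_j)$. Note that $\tau_n=\tau_0$.

Fix a set $J\subset\{1,\dots,n-1\}$ of {\it active\/} sides. Put
$\theta_j=\frac12$ for $j\in J$, and $\theta_j=0$ otherwise. The guide is
{\it adapted\/} if $\kappa_j\in\theta_j+\theta_{j+1}+\Z$ for all $j$. Given
$x$, put $x_{-1}=x$ and
\begin{equation}
\label{xj}
x_j=\begin{cases}x_{j-1}-\sgn\big(\tau_j+\ell_j(x_{j-1})\big)\,e_j&j\in J,\\
x_{j-1}&j\notin J.\end{cases}
\end{equation}

\begin{lemma}[Guide]
Suppose that the guide is adapted and that each $z_j$ is far out in the
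direction $u(\phi_j)$. Suppose that $|\tau_j+\ell_j(x_{j-1})|<\frac12$ for
$j=0,\dots,n$, and that this quantity is nonzero for $j\in J$. Then the
$T$-orbit of $z_0+x$ first returns to the far end of $\Sigma_0$ at $z_0-x_n$.
\end{lemma}

\startproof
We claim that the $\psi$-orbit enters $\Sigma_j$ at a point of
$z_j+x_j+(\theta_j+\Z)V_j$. This holds for $j=0$. If it holds for $j-1$, then
the orbit continues through points $z_j+x_{j-1}+mV_{j-1}$ with
$m\in\theta_j+\Z$. It enters $\Sigma_j$ when
$$|\tau_j+\ell_j(x_{j-1})+m|<\tfrac12.$$
If $j\notin J$ this gives $m=0$. If $j\in J$ it gives
$m=-\frac12\sgn(\tau_j+\ell_j(x_{j-1}))$, and by Equation \ref{jump} the entry
point is $z_j+x_j+mV_j$. This proves the claim. The orbit enters $\Sigma_n$ at
$z_n+x_n$, and $T$ sends this point to $z_0-x_n$.
\finishproof

Put $b_j=2|e_j|W_j$, so that $2e_j=b_jN_j$.

\begin{lemma}
\label{formula}
Suppose that $\tau_n=\tau_0$ and $\sum_{j=1}^nb_j\tau_j=0$. There are numbers
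$\beta_j$, depending smoothly on $P$ and $\tau$, such that for every $h$ the
guide with $\kappa_j=h\alpha_j+\beta_j$ has offsets $\tau_j$. It satisfies
$z_j=hN_j+O(1)$.
\end{lemma}

\startproof
Put $h_j=h+\sum_{i=1}^jb_i\tau_i$ and $z_j=o_j+h_jN_j+\tau_jV_j$. By Equation
\ref{jump} we also have $z_j=o_j+h_{j-1}N_j+\tau_jV_{j-1}$. Therefore
$$z_{j+1}-z_j=(h_j\alpha_j+\zeta_j+\tau_{j+1}-\tau_j)V_j.$$
Since $h_n=h$, $N_n=-N_0$ and $V_n=-V_0$, we have $z_n=2o_0-z_0$.
\finishproof

Now let $\Gamma$ be as in the Table Theorem. After conjugating by a
translation, we can rewrite it as
\begin{equation}
\Gamma=-\bar s_N\circ\dots\circ\bar s_1,\qquad
\bar s_i(x)=x-\sgn\big(\det(f_i,x-p_i)\big)f_i.
\end{equation}
The map $\bar s_i$ does not depend on the sign of $f_i$. Choose $f_0$ so that
$f_0,f_1,\dots,f_N$ is still increasing.

Suppose that $P$ contains a unit disk. Suppose that it has active sides
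$e_{j(i)}$ close to $\pm\rho f_i$ for $i=1,\dots,N$, and that its side $e_0$ is
nearly parallel to $f_0$ and has length at least $\rho|f_0|/2$. We define the
{\it target offsets\/} as follows.
\begin{itemize}
\item $\tau_j=-\rho\,\ell_j(p_i)$ when $j=j(i)$.
\item $\tau_j=0$ for the other $j\in\{1,\dots,n-1\}$.
\item $\tau_0=\tau_n$ is determined by $\sum_{j=1}^n b_j\tau_j=0$.
\end{itemize}
We have $W_j\geq4$, and $b_j\tau_j=O(\rho^2)$ for active $j$. So all target
offsets are $O(\rho)$, with constants depending only on $\Gamma$ and $f_0$.
Once $\rho$ is small in terms of these data and $B$, the inequalities in the
Guide Lemma hold for all $x\in\rho B$. Comparing Equation \ref{xj} with
$\bar s_i$, we obtain the following.

\begin{lemma}
\label{target}
Suppose in addition that $P$ has a far, adapted guide whose offsets are close
to the target offsets. Then $T$ contains a perturbation of $\Gamma$ over $B$,
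via $H(x)=z_0+\rho x$. Its letters are $2e_{j(i)}/\rho$, and its base points
tend to the $p_i$ as the offsets tend to their targets. If the active sides
equal $\pm\rho f_i$ and the active offsets equal their targets, then $T$
contains $\Gamma$ itself.
\end{lemma}

\subsection{Statement 1}
\label{exact}

Rescale by a rational factor so that the given convex body contains a disk of
radius $2$. Let $\phi_0$ be the angle of $f_0$, and sign the $f_i$ so that
their angles lie in $(\phi_0,\phi_0+\pi)$. Choose a polygon $P_0$ close to the
body, with no parallel sides and no side parallel to $f_1,\dots,f_N$, for
which $v(\phi)$ jumps at $\phi_0$.

The angles of the $f_i$ and of the sides of $P_0$ cut $[\phi_0,\phi_0+\pi]$
into $g$ {\it gaps\/}. We add to $P_0$ the sides $\rho f_i$, and three spare
sides in each gap. The result has $n=4g$ sides.

A new side at angle $\phi$ cuts off the corner $v(\phi)$ of $P_0$. The new
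sides at one corner, arranged by angle, form a convex chain. Exactly one
translate of this chain has its endpoints on the two old sides. The vertices
of the new polygon are affine functions of the new side vectors.

In each gap the spare sides have angles $\omega_1<\omega_2<\omega_3$ and
lengths $\rho+\mu\gamma_1$, $\rho+\mu\gamma_2$, $\rho+\mu\gamma_3$, where
$$(\gamma_1,\gamma_2,\gamma_3)=
\big(\sin(\omega_3-\omega_2),\,-\sin(\omega_3-\omega_1),\,
\sin(\omega_2-\omega_1)\big).$$
Note that $\sum\gamma_iu(\omega_i)=0$. The four parameters
$\omega_1,\omega_2,\omega_3,\mu$ in each gap make up a vector $\xi\in\R^n$.
Fix $\xi_0$ with all $\mu=0$.

\begin{lemma}
For small $\rho>0$, the derivative of $\xi\mapsto(\alpha_0,\dots,\alpha_{n-1})$
at $\xi_0$ is invertible.
\end{lemma}

\startproof
Equation \ref{alpha} is smooth in $(\rho,\xi)$ even at $\rho=0$, so it
suffices to treat $\rho=0$. We show that the derivative is block diagonal,
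with an invertible $4\times4$ block for each gap.

When all new sides have length zero, changing the $\omega_i$ moves no vertex.
It only moves the limits of integration in Equation \ref{alpha}. These three
variations span all changes of the four frequencies in the gap that preserve
their sum.

Changing $\mu$ moves only the two vertices between the spare sides of the
gap. The derivative of $\det(u(\phi),V_j)$ with respect to $\mu$ is
$$2\gamma_1\sin(\phi-\omega_1)\ \text{ on }(\omega_1,\omega_2),\qquad
2\gamma_3\sin(\omega_3-\phi)\ \text{ on }(\omega_2,\omega_3),$$
and zero elsewhere. Both expressions are positive. So the sum of the four
frequencies has nonzero derivative.
\finishproof

Fix a small rational $\rho>0$, and a small ball about $\xi_0$ on which all
side lengths are positive. Let $\beta(\xi)$ be given by Lemma \ref{formula}
for the target offsets. As $h\to\infty$, the map
$\xi\mapsto\alpha(\xi)+\beta(\xi)/h$ converges to $\alpha$ in $C^1$. So for
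large $h$ its image contains a fixed ball about $\alpha(\xi_0)$. This ball
contains $\kappa/h$ for some adapted $\kappa$. For the corresponding $\xi$,
Lemmas \ref{formula} and \ref{target} show that $T$ contains $\Gamma$ over
$B$.

Suppose now that $\Gamma$ is defined over $\F$. Keep the half-integers
$\kappa_j$ fixed and let the vertices of $P$ vary. Each $z_j$ is a rational
linear combination of the vertices. The only equalities needed in Lemma
\ref{target} are
$$e_{j(i)}=\rho f_i,\qquad
\det(f_i,z_{j(i)}-o_{j(i)})=-\rho\det(f_i,p_i).$$
These are linear equations over $\F$, and the other requirements are open.
The solutions over $\F$ are dense among the real solutions, so we can take
$P$ over $\F$.

\subsection{Statement 2}

\begin{lemma}
\label{indep}
For $n\geq4$, the frequencies of almost every convex $n$-gon are linearly
independent over $\Q$.
\end{lemma}

\startproof
Near a polygon without parallel sides, $e_j$ and $V_j$ are fixed linear
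functions of the vertices, and $N_j=e_j/\det(e_j,V_j)$. So the $\alpha_j$ are
rational functions. It suffices to show that an identity
$\sum m_j\alpha_j\equiv0$ forces all $m_j=0$. We take indices of the $m_j$
mod $n$.

Let $\Delta_j$ be the triangle spanned by side $j$ and $o_j$. The denominator
$\det(e_j,V_j)$ is a constant multiple of its signed area. Suppose that
$\Delta_j$ differs from all the other $\Delta_i$. The terms of the identity
that involve $N_j$ are
$$\det(N_j,\;m_jN_{j+1}-m_{j-1}N_{j-1}).$$
Multiply the identity by $\det(e_j,V_j)$, and specialize to a generic
configuration in which $o_j$ lies on the line of side $j$. The other
denominators do not vanish. We have $V_j=se_j$ and $V_{j-1}=(s+2)e_j$, where
$s$ is free. Since $\det(N_{j+1},V_j)=\det(N_{j-1},V_{j-1})=1$, we get
$m_j/s=m_{j-1}/(s+2)$. Hence $m_{j-1}=m_j=0$.

Suppose instead that $\Delta_i=\Delta_j$ for two different sides. These sides
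are adjacent, and $P$ lies in the parallelogram they span. So this triangle
has more than half the area of $P$. Two such triangles must overlap. They
then have a side $k$ of $P$ in common, and both equal $\Delta_k$. So there is
at most one exceptional pair $\{i,j\}$.

It follows that $m_k=0$ unless $\{k,k+1\}=\{i,j\}$. At most one term of the
identity survives, and so it vanishes too.
\finishproof

Let $P$ show the pattern $(f_0,\dots,f_N;\epsilon)$, with $\epsilon$ small.
Suppose that $P$ has no parallel sides and has independent frequencies. Give
the index $0$ to the side close to $\pm\rho f_0$. Let $\beta$ correspond to the
target offsets. By Kronecker's theorem there are arbitrarily large $h$ for
which $h\alpha+\beta$ is as close as we like to an adapted vector $\kappa$.
The guide is an affine function of $\kappa$, so the guide for this $\kappa$
has offsets as close as we like to the targets. Lemma \ref{target} now gives
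Statement 2.

\section{Moving Points}

\subsection{The Control Lemma}

\begin{lemma}[Control]
Let $p_1,\dots,p_m$ be distinct points, let $q_1,\dots,q_m$ be distinct
points, and let $\Phi$ be a finite set of directions. There are $\eta>0$ and
words $c_v$, depending continuously on $v=(v_1,\dots,v_m)$ for $|v_i|<\eta$,
such that $c_v$ translates the $\eta$-disk about $p_i$ by $q_i-p_i+v_i$. The
vectors of $c_v$ are pairwise non-parallel, and their directions avoid
$\Phi$.
\end{lemma}

\startproof
Consider one point $p$ of a finite configuration, and let $C$ be the convex
hull of the others. Suppose that $p$ and $q$ both lie outside $C$. There is a
polygonal path from $p$ to $q$ such that $C$ lies strictly to the left of the
line of each directed edge. Indeed, leave $p$ along a line with $C$ on its
left, go counterclockwise around a large circle by short chords, and come in
to $q$ along a line with $C$ on its left.

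Each edge is the vector of a slide whose line passes between that edge and
$C$. Together these slides carry $p$ to $q$ and fix $C$. Call this a
{\it move\/}. The conditions on the path are open, so we can take its
intermediate vertices rational and its directions generic. If there is a move
from $p$ to $q$, there is also one from $q$ to $p$.

Move the lexicographically least point of the configuration to a point of the
parabola $y=x^2$ lying to the right of the whole configuration. After $m$ such
moves, all the points lie on the parabola. There, each point is outside the
hull of the others. So any two labelled configurations on the parabola are
joined by moves, through vacant places if necessary. Finally, treat the $q_i$
in the same way and reverse the order of those moves. This gives $c_0$.

To get $c_v$, replace the last vertex $q_i$ of the last path of the $i$th point
by $q_i+v_i$, and keep all base points. All the conditions used are strict
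inequalities. They remain true for small $v$ and on small disks.
\finishproof

When we need several controls, we choose the words $c_0$ one after another,
each avoiding the directions already used. For small $v$ all the vectors
remain pairwise non-parallel.

\subsection{Formal Control}

A {\it formal vector\/} is an integer combination of letters, with the letters
treated as independent symbols. Suppose that a closed disk stays away from all
the lines as it passes through a word. Its {\it formal displacement\/} is the
formal sum of the vectors of those slides which move it. Small perturbations
of the word do not change the formal displacement.

\begin{lemma}[Formal Control]
Let $p_i,q_i,\Phi$ be as above. Let $e_1,e_2,t_1,\dots,t_d$ be pairwise
non-parallel vectors. Suppose that $q_i-p_i=\lambda_i$, where $\lambda_i$ is an
integer combination of $e_1,e_2$. Let $\nu_i$ be integer combinations of the
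$t_l$. There is $\eta>0$ such that, for all small $\delta>0$, some word gives
the $\eta$-disk about $p_i$ the formal displacement $\lambda_i+\delta\nu_i$,
for each $i$. Its letters are $e_1,e_2$, the $\delta t_l$, and new letters.
The new letters are independent of $\delta$, avoid $\Phi$, and are parallel
to no other letter.
\end{lemma}

\startproof
Start with the word $c_0$ from the Control Lemma, made of new letters. Let
$\mu_i$ be the formal displacement it gives to $p_i$. The formal vector
$\lambda_i-\mu_i$ has value $0$ in $\R^2$. Write $\lambda_i-\mu_i+\delta\nu_i$
as a sum of signed letters. At a moment when all the points are on the
parabola, we send the $i$th point around a loop that uses exactly these signed
letters, together with others that cancel formally.

Choose positively oriented affine coordinates in which this point is the
origin and the hull $C$ of the others lies in the open upper half plane. We
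choose the axes generically, parallel to no letter. Let $E=(R,0)$ and
$E'=(0,R)$ be two more new letters, with $R$ large. Take the following steps
in order:
\begin{enumerate}
\item $E$;
\item the given signed letters with positive second coordinate;
\item $E'$, $-E$, $-E$, $-E'$;
\item the given signed letters with negative second coordinate;
\item $E$.
\end{enumerate}
The steps in the second group take place at bounded distance from $(R,0)$, and
those in the fourth group at bounded distance from $(-R,0)$. The last step
starts within $O(\delta)$ of $(-R,0)$. So, for large $R$, the set $C$ lies to
the left of the line of every step, at a distance bounded below independently
of $\delta$. Hence each step is performed by a slide fixing $C$.

The letters $E$ and $E'$ cancel formally. The loop closes up to within
$O(\delta)$, so the rest of $c_0$ acts as before.
\finishproof

\section{Proof of the Ordering Theorem}

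The theorem follows from the next two lemmas and transitivity. In both,
robustness holds for the reason given in \S\ref{contain}.

\subsection{Repeating a Letter}

\begin{lemma}
Over any disk $B$, every program $\Gamma$ is robustly contained in a simple
program.
\end{lemma}

\startproof
Suppose that $\Gamma$ has $m$ slides and letters $g_1,\dots,g_r$. Choose an odd
number $L\geq m$. For each $k=0,\dots,r$ choose distinct points $p_{k,i}$, with
$i=1,\dots,L$. For $k\geq1$ we require that $p_{k,i}$ lie on the line $\R g_k$
exactly when $i\leq m$ and the $i$th slide of $\Gamma$ has letter $g_k$.

Let $s_k$ be the slide with vector $\delta g_k$ along $\R g_k$. Define
$$\Gamma'=-c_r\circ s_r\circ\dots\circ c_1\circ s_1\circ c_0.$$
Here the $c_k$ come from the Control Lemma. For $k<r$, the word $c_k$ carries
$p_{k,i}$ to $p_{k+1,i}+\delta v_{k,i}$. The word $c_r$ carries $p_{r,i}$ to
$-p_{0,i+1}+\delta v_{r,i}$, with $i$ taken mod $L$. The vectors $v_{k,i}$ will
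be chosen independently of $\delta$. For small $\delta$, the program $\Gamma'$
is simple.

Follow the point $p_{0,1}+\delta x$ through $L$ iterates, using the coordinate
$x\mapsto p_{k,i}+\delta x$ near $p_{k,i}$. In these coordinates:
\begin{itemize}
\item $s_k$ is the slide with vector $g_k$ along $\R g_k$ if $p_{k,i}$ is on
this line, and is a translation otherwise;
\item each control is a translation that we can choose freely;
\item each iterate ends with a negation.
\end{itemize}
We meet the letters of $\Gamma$ in the correct order. There is a free
translation before and after each slide, and $L$ is odd. So we can choose the
$v_{k,i}$ to make the composition equal to $\Gamma$. For small $\delta$, all
this takes place within the disks of the Control Lemma. The intermediate
iterates lie near $p_{0,2},\dots,p_{0,L}$, and so miss $p_{0,1}+\delta B$.
\finishproof

\subsection{Sorting the Letters}

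We first describe a clock. Consider
$$\sigma_1(x,y)=(x-\sgn y,\;y),\qquad \sigma_2(x,y)=(x,\;y+\sgn x).$$
Up to translations these are slides, with vectors $(2,0)$ and $(0,2)$. The map
$M=\sigma_2\sigma_1$ commutes with negation. For an integer $r\geq2$, the
$M$-orbit of $y_0=(r-\frac12,\frac12)$ begins
$$M^i(y_0)=\begin{cases}(r-\frac12-i,\;\frac12+i)&0\leq i\leq r-1,\\
(r-\frac12-i,\;2r-\frac32-i)&r\leq i\leq2r-1.\end{cases}$$
Put $L=2r-1$. The first $L$ of these points are distinct and lie in the upper
half plane, and $M^L(y_0)=-y_0$. Hence $y_0$ has exact period $L$ under $-M$.
All coordinates met along the way lie in $\Z+\frac12$, so this orbit avoids the
lines of $\sigma_1$ and $\sigma_2$.

\begin{lemma}
Over any disk $B$, every simple program $\Gamma=a-w$ is robustly contained in
an increasing program.
\end{lemma}

\startproof
Let $g_1,\dots,g_m$ be the vectors of $w$, in order, and take $L\geq m$. Choose
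an angle $\phi_0$ parallel to none of them. Conjugate the clock by a generic
orientation preserving linear map which sends the two coordinate vectors to
vectors with increasing angles in $(\phi_0,\phi_0+\pi)$. Then scale the clock
by a large factor $R$.

Insert into the clock one new slide with vector $g_i$ for each $i$. Order all
$m+2$ slides by the angles of their lines in $(\phi_0,\phi_0+\pi)$. The result
$\Gamma'$ is an increasing program. It remains to position the new lines.

At the place where $g_i$ has been inserted, the clock orbit passes through $L$
distinct points, one in each iterate. By genericity, no two of them differ by
a vector parallel to $g_i$. We put the line for $g_i$ at bounded distance from
the point belonging to the $i$th iterate. Its distance from the other $L-1$
points is then of order $R$.

Now follow a point at bounded distance from the clock orbit for $L$ iterates,
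and record its displacement $x$ from that orbit. The clock slides do not
change the displacement. The slide with vector $g_i$ acts as a slide during
the $i$th iterate, and as a fixed translation during the others. After
rewriting, the total effect is
$$x\mapsto b-\widetilde w(x).$$
Here $\widetilde w$ has vectors $g_1,\dots,g_m$, in this order. By
\S\ref{programs} we may prescribe its lines freely, and $b$ does not depend on
them.

Put $z=(b-a)/2$ and choose $\widetilde w(x)=w(x-z)+z$. Then
$$b-\widetilde w(x+z)=\Gamma(x)+z.$$
All these choices are independent of $R$. For large $R$, the intermediate
iterates lie near the other points of the clock orbit, far from the starting
disk. So $\Gamma'$ contains $\Gamma$ over $B$, via a translation.
\finishproof

\section{Proof of the Simulation Theorem}

\subsection{Cutting and Gluing}
\label{cutglue}

Choose lines $A_1,\dots,A_p$ containing all sides of the pieces of $S$. They
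divide $D$ into convex cells. Each cell is specified by a sign vector $\sigma$
recording its sides of the lines, and $S$ translates it by some vector
$t_\sigma$. Choose lines $B_1,\dots,B_q$ containing all sides of the images of
the cells. The sign vector $\sigma'$ of $S(x)$ with respect to the $B_i$
determines the image cell containing $S(x)$. So $\sigma'$ determines the sign
vector $\sigma$ of $x$.

We operate on points which carry labels. There are three {\it operations\/}.
\begin{itemize}
\item A {\it cut\/} along a line appends to the label the side of the line on
which the point lies.
\item A {\it glue\/} along a line deletes the last entry of the label. It is
used only when this entry is the side on which the point lies.
\item An {\it idle\/} operation does nothing.
\end{itemize}
Between operations we may translate the point by a vector depending on its
label, and we may rename the labels injectively. We only consider labels that
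actually occur.

Start with $x\in D$ and the empty label. Cut along $A_1,\dots,A_p$. Translate
by $t_\sigma$. Cut along $B_1,\dots,B_q$. Rename $(\sigma,\sigma')$ as
$\sigma'$, which is injective by what we said above. Glue along
$B_q,\dots,B_1$. We end with $S(x)$ and the empty label. This procedure is
defined for all $x$ outside finitely many segments.

\subsection{Statement 1}

Choose vectors $e_1,\dots,e_r$, one for each direction among our lines, and
use them to orient the lines. Let $s_k$ be the slide with vector $e_k$ along
$\R e_k$. Insert idle operations so that there are $Mr$ operations in all, and
so that the $i$th one is either idle or uses a line parallel to $e_k$, where
$k\equiv i$ mod $r$. We say that this operation {\it belongs to\/} $s_k$.

To each operation and each of its labels we assign a {\it dock\/} $z$ and a
chart
$$\iota(x)=z+\delta(x-y).$$
For a glue we use the label after the deletion. For a cut or a glue, $z$ lies
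on $\R e_k$ and $y$ lies on the line of the operation. For an idle operation,
$z$ lies to the left of $\R e_k$ and $y=0$. When $\delta$ is small, $s_k$
performs all the operations belonging to it at once, as follows.
\begin{itemize}
\item {\it Cut.} The point enters at $\iota(x)$. It leaves at $\iota(x)$ or
$\iota(x)+e_k$, according as $x$ is to the left or right of the line.
\item {\it Glue.} The point enters at $\iota(x)$ or $\iota(x)-e_k$, according
as $x$ is to the left or right of the line. It leaves at $\iota(x)$.
\item {\it Idle.} The point enters and leaves at $\iota(x)$.
\end{itemize}
So a point with a given label enters at a position $z_1+\delta(x-y)$, and a
point with a given label leaves at a position $z_2+\delta(x-y)$. We call $z_1$
an {\it entrance\/} and $z_2$ an {\it exit\/}. Choose the docks so far apart
that, for each $k$, all the entrances of $s_k$ are distinct and all the exits
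of $s_k$ are distinct. They do not depend on $\delta$.

After $s_k$ we place a control $c_k$. It carries each exit to the entrance for
the same label, possibly renamed, at the next operation. The last operation
is followed by the first. This is an injective map from exits to entrances. If
the exit is $z_2$ with chart point $y$, the entrance is $z_1$ with chart point
$y'$, and the procedure calls for a translation by $t_*$, then $c_k$ must
translate by
\begin{equation}
\label{transfer}
z_1-z_2+\delta(t_*+y-y').
\end{equation}
For small $\delta$ the Control Lemma provides such a word. Put
$$w=c_r\circ s_r\circ\dots\circ c_1\circ s_1.$$
If $H$ is the chart of the first operation, then $w^M\circ H=H\circ S$. The
intermediate iterates lie near other entrances of $s_1$, and so miss $H(D)$.

It remains to deal with the negation in a program. Let $Q$ be the set of
entrances of $s_1$. Choose $a$ so that $a-Q$ lies far to the left of $\R e_1$.
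Before choosing the controls, add one {\it mirror track\/} for each point of
$a-Q$. This is a closed cycle of $r$ new idle docks, one for each $s_k$,
starting at that point. The controls carry each of these docks exactly to the
next. So $w$ is the identity on a disk about each point of $a-Q$, of radius
independent of $\delta$.

Let $\Gamma=a-w$. Whenever $w(x)$ is within $O(\delta)$ of $Q$, the point
$\Gamma(x)$ lies in one of these disks, and so
$$\Gamma^2(x)=a-\big(a-w(x)\big)=w(x).$$
Hence $\Gamma$ has a copy of $S$, with return time $2M$.

\subsection{Statement 2}

Now let $S=S_t$ be in general position. We take $r=2$, with $e_1=(1,0)$ and
$e_2=(0,1)$. The lines $A_i$ and $B_i$ can be taken through points of
$\Lambda$, so we choose all chart points $y$ in $\Lambda$. We choose all docks,
and $a$, in $\Z^2$.

Each vector in Equation \ref{transfer} is now an integer combination of
$e_1,e_2,\delta t_1,\dots,\delta t_d$. We build $c_1$ and $c_2$ with the Formal
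Control Lemma, so that these combinations are the formal displacements. Around
each mirror track the total formal displacement is zero. Fix a small $\delta$.
The result is a program $\Gamma$, in which letters may be repeated.

Consider a small perturbation of $\Gamma$. The lines of the two slides $s_1$
and $s_2$ still cross. Conjugate by the affine map, close to the identity,
which sends their crossing point to $0$ and their vectors to $e_1$ and $e_2$.
After this conjugation, $s_1$ and $s_2$ are exactly what they were before. The
letters $\delta t_l$ have become $\delta t_l'$, for some $t'$ close to $t$.

Formal displacements do not change under perturbation. So the controls still
translate by the vectors in Equation \ref{transfer}, now evaluated at $t'$. For
the same reason, $w$ is still the identity on the mirror disks. The change in
$a$ is therefore harmless, because $a$ cancels in $\Gamma^2$.

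Thus the perturbed program carries out the procedure of \S\ref{cutglue}, with
$t'$ substituted for $t$ in every line and every translation. The set of labels
which occur at each stage is determined by the order of the coordinates of
finitely many points of $\Lambda$. By general position, this set is the same
for $t'$ as for $t$. So the procedure computes $S_{t'}$, and the perturbed
program has a copy of $S_{t'}$ with return time $2M$.

Finally, $t'$ is obtained by expressing $d$ of the perturbed letters in the
basis formed by two others, and dividing by $\delta$. This completes the proof
of the Simulation Theorem.

\section{References}

\begin{itemize}
\item[{[{\bf AF}]}] A. Avila and G. Forni, {\it Weak mixing for interval
exchange transformations and translation flows\/}, Ann. of Math. {\bf 165}
(2007).
\item[{[{\bf B}]}] C. H. Bennett, {\it Logical reversibility of
computation\/}, IBM J. Res. Develop. {\bf 17} (1973).
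\item[{[{\bf BKRT}]}] A. Belyi, A. Kanel-Belov, P. Rukhovich and V. Timorin,
{\it Aperiodic points for outer billiards\/}, arXiv:2311.09643.
\item[{[{\bf G}]}] D. Genin, {\it Regular and Chaotic Dynamics of Outer
Billiards\/}, Ph.D. thesis, Pennsylvania State University (2005).
\item[{[{\bf GS}]}] E. Gutkin and N. Sim\'anyi, {\it Dual polygonal billiards
and necklace dynamics\/}, Comm. Math. Phys. {\bf 143} (1992).
\item[{[{\bf GTS}]}] S. Gonchenko, D. Turaev and L. Shilnikov, {\it Homoclinic
tangencies of arbitrarily high orders in conservative and dissipative
two-dimensional maps\/}, Nonlinearity {\bf 20} (2007).
\item[{[{\bf H}]}] W. P. Hooper, {\it Renormalization of polygon exchange maps
arising from corner percolation\/}, Invent. Math. {\bf 191} (2013).
\item[{[{\bf Ko}]}] R. Ko{\l}odziej, {\it The antibilliard outside a
polygon\/}, Bull. Polish Acad. Sci. Math. {\bf 37} (1989).
\item[{[{\bf M}]}] J. Moser, {\it Is the solar system stable?\/}, Math.
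Intelligencer {\bf 1} (1978).
\item[{[{\bf MR}]}] E. Miranda and I. Ramos, {\it Two-dimensional billiards are
Turing complete\/}, arXiv:2512.19156.
\item[{[{\bf N}]}] B. H. Neumann, {\it Sharing ham and eggs\/}, Iota,
Manchester University (1959).
\item[{[{\bf S1}]}] R. E. Schwartz, {\it Unbounded orbits for outer
billiards\/}, J. Mod. Dyn. (2007), arXiv:math/0702073.
\item[{[{\bf S2}]}] R. E. Schwartz, {\it Outer Billiards on Kites\/}, Annals of
Mathematics Studies {\bf 171} (2009).
\item[{[{\bf S3}]}] R. E. Schwartz, {\it Outer billiards and the pinwheel
map\/}, arXiv:1004.3025.
\item[{[{\bf S4}]}] R. E. Schwartz, {\it Outer billiards on the Penrose kite:
compactification and renormalization\/}, arXiv:1102.4635.
\item[{[{\bf S5}]}] R. E. Schwartz, {\it Survey lecture on billiards\/}, Proc.
Int. Cong. Math. 2022, Vol. 4, 2392--2429.
\item[{[{\bf So}]}] A. Sorrentino, {\it Unbounded orbits in $C^1$-generic
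centrally symmetric strictly convex outer billiards\/}, arXiv:2610.06418.
\item[{[{\bf T1}]}] S. Tabachnikov, {\it On the dual billiard problem\/}, Adv.
Math. {\bf 115} (1995).
\item[{[{\bf T2}]}] S. Tabachnikov, {\it A proof of Culter's theorem on the
existence of periodic orbits in polygonal outer billiards\/}, arXiv:0706.1003.
\item[{[{\bf VS}]}] F. Vivaldi and A. Shaidenko, {\it Global stability of a
class of discontinuous dual billiards\/}, Comm. Math. Phys. {\bf 110} (1987).
\end{itemize}

\end{document}
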